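\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\O{\mathcal{O}}
\def\cW{\mathcal{W}}
\def\ov{\overline}
\def\wt{\widetilde}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{Smooth families with prescribed rational locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

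\begin{abstract}
Given any family of complex projective fibrations, consider the set of
parameters for which the fibration has a rational section. We prove that, over
a dense open subset of the parameter space, this set is exactly the locus of
rational fibers of a smooth projective family. The remaining fibers are not
retract rational, although every fiber has unirational parametrizations of
coprime degrees. As an application, the only restriction on which prime-degree
Hecke orbits of a non-CM elliptic curve can make up a rational locus is that
the set of degrees be recursively enumerable.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon X \to T$ be a smooth family of complex projective varieties,
parameterized by a variety $T$, and let
\[
\Rat(f) := \{\, t \in T(\C) \mid \text{$X_t$ is rational}\,\}
\]
be its \emph{rational locus}. De Fernex and Fusi \cite{dFF} asked what the
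algebraic structure of this set is, and proved that for families of threefolds
it is a countable union of closed subsets. Kontsevich and Tschinkel \cite{KT},
following the work of Nicaise and Shinder \cite{NS} on stable rationality,
proved the same in every dimension. This leaves the opposite half of the
problem.

\begin{question}
\label{q}
Which countable unions of closed subsets of $T$ are rational loci?
\end{question}

Our result is that a very large class of them are. Let $B \to T$ be a morphism
of finite type whose fibers are varieties, and let $V \to B$ be an arbitrary
projective morphism. We call
\[
\Sec(V/B) := \{\, t \in T(\C) \mid \text{$V_t \to B_t$ has a rational section}\,\}
\]
a \emph{section locus}. Nothing is assumed on the fibers of $V \to B$: they may
be singular, reducible, or of general type. Thus a section locus is the set of
parameters for which a given system of homogeneous equations has a nontrivial
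solution in a function field.

\begin{thm}
\label{t:main}
Let $S \subset T(\C)$ be a section locus. There are a dense open set
$T^\circ \subset T$ and a smooth family of projective varieties
$f \colon X \to T^\circ$ with the following properties.
\begin{enumerate}
\item[(a)] $\Rat(f) = S \cap T^\circ$.
\item[(b)] If $t \in T^\circ(\C) \smallsetminus S$, then $X_t$ is not retract
rational, and in particular not stably rational.
\item[(c)] Every fiber $X_t$ has two unirational parametrizations of coprime
degrees.
\end{enumerate}
\end{thm}

Rationality is decided here for every fiber, and not only for the very general
one. By (c), all fibers have an integral Chow decomposition of the diagonal, so
neither zero-cycles nor unramified cohomology distinguish the rational fibers
from the others.

The theorem gives a complete answer to Question~\ref{q} for a natural class of
sets. Fix a complex elliptic curve $E$ without complex multiplication, and let
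$E_j$ be the elliptic curve with invariant $j$. If $E_j$ is isogenous to $E$,
let $\delta(j)$ be the least degree of an isogeny $E \to E_j$. For a set $A$ of
positive integers, put
\[
S_A := \{\, j \in \C \mid \text{$E_j$ is isogenous to $E$ and $\delta(j) \in A$}\,\}.
\]

\begin{cor}
\label{c:hecke}
Let $A$ be a set of positive integers that contains all positive divisors of
its elements, for instance any set of primes together with $1$. The following
are equivalent.
\begin{enumerate}
\item[(i)] There is a smooth family of projective varieties $f$ over a dense
open set $T^\circ \subset \A^1$ such that $\Rat(f) = S_A \cap T^\circ$.
\item[(ii)] The set $A$ is recursively enumerable.
\end{enumerate}
\end{cor}

The proof of the theorem rests on an elementary remark. Let $g$ be a system of
$r$ quadratic forms over a field, and consider the system
$s_1g(x^1) + \dots + s_rg(x^r)$, where the $s_j$ are indeterminates. If $g$ has
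no nontrivial zero, then neither does the new system. If $g$ has one, then the
new system vanishes on a linear space of dimension $r$, which is just enough to
solve $r$ equations by linear algebra. We perturb the new system so that in the
second case its total space is a rational complex variety
(Proposition~\ref{p:rational}), while in the first case it degenerates to a
scheme on which two points cannot be joined by rational curves over a suitable
function field (Proposition~\ref{p:irrational}).

We do not settle Question~\ref{q} in full, since we do not know whether every
rational locus is generically a section locus. Also, our families have large
relative dimension. They say nothing on whether rationality is invariant in
smooth projective families of threefolds.

The first smooth families with both rational and irrational fibers are the
quadric surface bundles of Hassett, Pirutka and Tschinkel \cite{HPT}, which
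Schreieder \cite{Sch} extended to other quadric bundles. These are the closest
precedents of Theorem~\ref{t:main}: a section of a quadric bundle over $\P^n$
makes its total space rational, and the very general member is shown to be
irrational by degeneration. For cubic fourfolds, the main example discussed in
\cite{dFF}, the rational locus contains Hassett's countably many families
\cite{Has} and is a proper subset \cite{KKPY}. According to the recent preprint
\cite{OAI}, it does not follow the predicted arithmetic pattern of
discriminants. Corollary~\ref{c:hecke} shows that, in a general family, patterns
of this kind can be as irregular as an algorithm allows.

We use several ideas from earlier work. The degeneration method is due to
Voisin \cite{Voi}, and its version for $R$-equivalence to Colliot-Th\'el\`ene
and Pirutka \cite{CTP}; see also \cite{A1} for recent work on
$\A^1$-connectedness by degeneration. Gong, Liang and Xu \cite{GLX} degenerate
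the rational base of a fibration to the normal cone of a non-uniruled divisor,
as we do. Lemma~\ref{l:springer} is Springer's classical argument, applied to a
system of forms. In the proof of the corollary, integers are encoded by twisted
elliptic curves as in Denef \cite{Den}, and algebraic dependence is detected by
a conic as in Kim--Roush \cite{KR} and Eisentr\"ager \cite{Eis}.

\section{General properties}

All fields have characteristic zero, and varieties are geometrically integral.
Points of $T$ are closed points.

A variety $W$ is \emph{retract rational} if the identity of some dense open
subset of $W$ factors through an open subset of an affine space. This is a
birational property, and stably rational varieties have it. If a product of
complex varieties is retract rational, then so is each factor, as one sees by
restricting to a general slice. If $W$ is defined over a subfield of $\C$ and
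$W_\C$ is retract rational, then $W$ is retract rational over a finite extension
of that subfield, by spreading out the factorization and specializing.

For a proper scheme $P$ over a field $L$, \emph{$R$-equivalence} is the
equivalence relation on $P(L)$ generated by $\gamma(a) \sim \gamma(a')$, for
morphisms $\gamma \colon \P^1_L \to P$ and $a,a' \in \P^1(L)$. We need two known
facts. For the first one, see \cite[Theorem~2.3.6]{AM}.

\begin{prop}
\label{p:Rtrivial}
If $X$ is a smooth projective retract rational variety over a field $\Omega$,
then for every field extension $L \supset \Omega$ any two points of $X(L)$ are
$R$-equivalent.
\end{prop}

The second one is the specialization of $R$-equivalence (cf.~\cite{Kol}). We
recall the proof, since we apply it to a singular scheme.

\begin{prop}
\label{p:specialize}
Let $F$ be a field and let $P$ be a projective scheme over $F[[\pi]]$. Two
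$R$-equivalent $F((\pi))$-points of the generic fiber specialize to
$R$-equivalent $F$-points of the closed fiber.
\end{prop}

\begin{proof}
A morphism from $\P^1$ to the generic fiber extends to a regular surface
obtained from $\P^1_{F[[\pi]]}$ by successively blowing up closed points. It
suffices to see that all $F$-points of the closed fiber of such a surface are
$R$-equivalent. This follows by induction on the number of blow-ups. Indeed,
nonconstant maps from $\P^1_F$ lift to a blow-up, and two distinct $F$-points
with the same image lie on an exceptional curve isomorphic to $\P^1_F$.
\end{proof}

We say that a system of quadratic forms is \emph{isotropic} over a field if the
forms have a common nontrivial zero over that field, and \emph{anisotropic}
otherwise. Section loci have the following normal form.

\begin{prop}
\label{p:normal}
Let $S = \Sec(V/B)$. After replacing $T$ by a smooth dense affine open subset,
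there are integers $n,r \ge 1$ and quadratic forms $g_1,\dots,g_r$ in variables
$x_0,\dots,x_N$, with coefficients in $\O(T)[b_1,\dots,b_n]$, such that the
following holds. Let $K = \C(b_1,\dots,b_n)$, and let $g^t$ be the system
obtained by evaluating the coefficients at $t \in T$. Then, for every $t$,
\begin{enumerate}
\item[(a)] $g^t$ is isotropic over $K$ if and only if $t \in S$;
\item[(b)] $g^t$ is isotropic over $K(b_1^{1/2})$ and over $K(b_1^{1/3})$.
\end{enumerate}
\end{prop}

\begin{proof}
A dense open subset of the generic fiber of $B \to T$ is finite and \'etale over
an open subset of an affine space, whose coordinates we call $b_2,\dots,b_n$.
After shrinking $T$, we obtain an open set $B^\circ \subset B$ meeting every
fiber, and a finite \'etale $T$-morphism from $B^\circ$ onto a principal open
set $U \subset T \times \A^{n-1}$. Let $V' \to U$ be the Weil restriction of
$V|_{B^\circ}$ along this morphism (cf.~\cite[Section~7.6]{BLR}). It is
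projective, and $V'_t \to U_t$ has a rational section if and only if $t \in S$.

Let $b_1$ be a new coordinate. Over $U \times (\A^1 \smallsetminus \{0\})$, let
$V''$ be the disjoint union of the pullback of $V'$ and of the two finite covers
$c^2 = b_1$ and $c^3 = b_1$. These covers have no $K$-points, and a $K$-point of
the pullback of $V'_t$ gives a rational section of $V'_t \to U_t$ by
specializing $b_1$. So the fiber of $V''$ over the generic point of
$\{t\} \times \A^n$ has a $K$-point if and only if $t \in S$, and it always has
points over the two fields in (b).

Finally, embed $V''$ in a projective space over its affine base. After a
Veronese embedding it is cut out by finitely many quadrics, and we clear the
denominators of their coefficients by multiplying by units.
\end{proof}

In what follows, $\epsilon_1 = 1$ and $\epsilon_\alpha = 0$ for $\alpha > 1$.

\begin{lem}
\label{l:springer}
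Let $g_1,\dots,g_r$ be an anisotropic system of quadratic forms in $N+1$
variables over a field $K_0$. Let $x^1,\dots,x^r$ be vectors of $N+1$ variables
each, and let $w$ be one more variable. Then the system
\begin{equation}
\label{eq:G}
G_\alpha(x,w) := \sum_{j=1}^r s_j\, g_\alpha(x^j) + \epsilon_\alpha w^2,
\qquad 1 \le \alpha \le r,
\end{equation}
is anisotropic over the rational function field $K_0(s_1,\dots,s_r)$.
\end{lem}

\begin{proof}
Suppose that there is a nontrivial zero. We may take its entries in
$K_0[s_1,\dots,s_r]$. Order the monomials lexicographically. Let $\mu_j$ be the
leading monomial of $x^j$, viewed as a polynomial with vector coefficients, and
let $\mu_0$ be that of $w$; we disregard those of $x^j$ and $w$ that are zero.
The monomials $\mu_0^2$ and $s_j\mu_j^2$ are distinct, because their exponents
differ modulo $2$. Let $\mu$ be the largest one. If $\mu = \mu_0^2$, then the
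coefficient of $\mu$ in $G_1$ is nonzero, a contradiction. If
$\mu = s_j\mu_j^2$, then the coefficient of $\mu$ in $G_\alpha$ is
$g_\alpha(v)$, where $v \ne 0$ is the leading coefficient of $x^j$. Thus $v$ is
a common zero of the $g_\alpha$, again a contradiction.
\end{proof}

\section{The construction}

We begin with a single system of quadratic forms $g_1,\dots,g_r$ in
$x_0,\dots,x_N$, with coefficients in $\C[b_1,\dots,b_n]$, where $n,r \ge 1$. We
keep the notation $K = \C(b_1,\dots,b_n)$, and define $G_\alpha$ by
\eqref{eq:G}. Let $D = n+r+1$, and let
\[
z = (z_1,\dots,z_D) = (b_1,\dots,b_n,s_1,\dots,s_r,y)
\]
be coordinates on $\A^D$. Fix a transcendental number $\sigma$, and set
\[
h(z) = y + \sigma\Bigl(1 + \sum_{i=1}^D z_i^{D+2}\Bigr),
\qquad
\ell(x) = x_0 + yx_1 + \dots + y^Nx_N.
\]
Let $Y \subset \A^D$ be the hypersurface $h = 0$. Its closure
$\ov Y \subset \P^D$ is the geometric generic member of a pencil, defined over
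$\Q$, that contains the Fermat hypersurface. Therefore $\ov Y$ is smooth and
irreducible. Its canonical bundle is $\O(1)$, so it is not uniruled.

Let $Z$ be the closed subscheme of the affine space with coordinates
$(z,x^1,\dots,x^r,w,\theta)$ defined by the $r+1$ equations
\begin{equation}
\label{eq:Z}
h(z) = \theta w, \qquad G_\alpha(x,w) = \ell(x^\alpha) \quad (1 \le \alpha \le r).
\end{equation}
We view $Z$ as a scheme over the $\theta$-line, with fibers $Z_\tau$. Each fiber
contains a copy of $Y$, given by $x = 0$ and $w = 0$. Along this copy, the
differentials of the equations of $Z_\tau$ are $dh - \tau\,dw$ and
$-\sum_i y^i\,dx^\alpha_i$, which are linearly independent.

Fix $\tau \in \C^*$. Consider the open subset of $Z_\tau$ where the Jacobian
matrix has rank $r+1$, and let
\[
W = W(g,\sigma,\tau)
\]
be its connected component containing $Y$. It is a smooth variety of dimension
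$D + rN$.

\begin{prop}
\label{p:rational}
Suppose that $g$ is isotropic over $K(b_1^{1/e})$ for some $e \ge 1$. Then $W$
has a unirational parametrization of degree dividing $e$. In particular, if $g$
is isotropic over $K$, then $W$ is rational.
\end{prop}

\begin{proof}
Let $A' \to \A^D$ be the cover $c^e = b_1$, so that $A'$ is again an affine
space. Choose a nontrivial zero $v$ of $g$ with entries in
$\C[c,b_2,\dots,b_n]$. Since $v$ does not involve $y$, the polynomial $\ell(v)$
is not zero. The open set $A^\circ \subset A'$ where $c\,\ell(v) \ne 0$ is
\'etale over $\A^D$. Its image meets $Y$, because $c\,\ell(v)$ does not involve
$s_1$, and $h = 0$ can be solved for $s_1$ whatever the values of the other
coordinates.

Over $A^\circ$, rescale $v$ so that $\ell(v) = 1$. We can then write uniquely
\[
x^j = u^j + \lambda_j v \qquad\text{with}\qquad \ell(u^j) = 0,
\]
and the last $N$ entries of $u^j$ are free coordinates. Denote by
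$g_\alpha(u,v) = g_\alpha(u+v) - g_\alpha(u) - g_\alpha(v)$ the associated
bilinear form. As $g_\alpha(v) = 0$, the equations of
$Z_\tau \times_{\A^D} A^\circ$ become $w = h/\tau$ and
\[
\lambda_\alpha - \sum_{j=1}^r s_j\,g_\alpha(u^j,v)\,\lambda_j
= \sum_{j=1}^r s_j\,g_\alpha(u^j) + \epsilon_\alpha h^2/\tau^2,
\qquad 1 \le \alpha \le r.
\]
This is a square linear system in $\lambda_1,\dots,\lambda_r$, whose matrix is
the identity when $u = 0$. Let $O \subset Z_\tau \times_{\A^D} A^\circ$ be the
open set where the matrix is invertible. It is isomorphic to a dense open subset
of $A^\circ \times \A^{rN}$, so it is a smooth rational variety of dimension
$D + rN$. It contains the inverse image of $Y$, which is nonempty.

The map $O \to Z_\tau$ is \'etale. Its image is thus an irreducible open set
which meets $Y$, and along which $Z_\tau$ is smooth of codimension $r+1$. Hence
it is a dense open subset of $W$. The function field of $O$ is obtained from
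$\C(W)$ by adjoining an $e$-th root of $b_1$, so its degree divides $e$.
\end{proof}

\begin{prop}
\label{p:irrational}
Let $k \subset \C$ be an algebraically closed subfield such that $g$ has
coefficients in $k[b_1,\dots,b_n]$. Suppose that $\sigma$ and $\tau$ are
algebraically independent over $k$, and that $g$ is anisotropic over
$k(b_1,\dots,b_n)$. Then $W$ is not retract rational.
\end{prop}

\begin{proof}
Let $\kappa$ be the algebraic closure of $k(\sigma)$ in $\C$. We regard $Y$ and
$Z$ as schemes over $\kappa$. Let $F = \kappa(Y)$, and let $\eta \in Y(F)$ be
the generic point.

We first show that the system $G_1,\dots,G_r$ is anisotropic over $F$. Write
$b = (b_1,\dots,b_n)$ and $s = (s_1,\dots,s_r)$. By the Newton--Puiseux theorem
we can embed $\kappa$ in $\bigcup_m k((\sigma^{1/m}))$ over $k(\sigma)$. This
gives an injection
\[
\kappa[b,s] \longrightarrow \Lambda := \bigcup_{m \ge 1} k(b,s)((\sigma^{1/m})).
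\]
Since $h \equiv y$ modulo $\sigma$, the equation $h = 0$ has a solution
$y \in k[b,s][[\sigma]]$. So the injection extends to
$\kappa[Y] = \kappa[b,s,y]/(h)$. The extension is still injective, because
$\kappa[Y]$ is a domain that is finite over $\kappa[b,s]$. Thus $F$ embeds in
$\Lambda$ over $k(b,s)$. Now the $G_\alpha$ have coefficients in $k[b,s]$. If
they had a nontrivial zero over $\Lambda$, its term of lowest order in $\sigma$
would be a nontrivial zero over $k(b,s)$. This is excluded by
Lemma~\ref{l:springer}.

Next, let $P$ be the closure of $Z$ in $\P^D \times \P^{r(N+1)+1} \times \A^1$,
where the middle factor has homogeneous coordinates $(x^1:\dots:x^r:w:\xi)$ and
$\xi = 0$ is the hyperplane at infinity. The scheme $P$ is projective over the
$\theta$-line, and those of its points that lie over $\A^D \subset \P^D$ satisfy
\begin{equation}
\label{eq:P}
\xi\,h(z) = \theta w, \qquad G_\alpha(x,w) = \xi\,\ell(x^\alpha).
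\end{equation}
Let $P_0$ be the fiber over $\theta = 0$, and let $q \colon P_0 \to \P^D$ be the
projection. We claim that
\[
\Sigma := \{\, p \in P_0(F) \mid q(p) = \eta \,\}
\]
is a union of $R$-equivalence classes. Indeed, let
$\gamma \colon \P^1_F \to (P_0)_F$ be a morphism with $\gamma(a) \in \Sigma$ for
some $a \in \P^1(F)$. By \eqref{eq:P} and the anisotropy of $G$ over $F$, we
have $\xi \ne 0$ at $\gamma(a)$. Since $\xi h = 0$ on the part of $P_0$ over
$\A^D$, the map $q \circ \gamma$ sends a neighborhood of $a$ into $Y$. It is
therefore a morphism $\P^1_F \to \ov Y_F$ passing through the generic point
$\eta$. As $\ov Y$ is not uniruled, this morphism is constant. Hence $\gamma$
sends all of $\P^1(F)$ into $\Sigma$, which proves the claim.

Suppose now that $W$ is retract rational. Since $\tau$ is transcendental over
$\kappa$, the complex variety $W$ is obtained by extension of scalars from an
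open subset of the generic fiber of $Z \to \A^1_\kappa$. Here we use that a
smooth connected scheme with a rational point is geometrically integral. We
denote this variety over $\kappa(\tau)$ also by $W$. It becomes retract rational
over a finite extension $\Omega$ of $\kappa(\tau)$. Choose a $\kappa$-embedding
$\Omega \subset \kappa((\pi))$ with $\tau = \pi^m$ for some $m \ge 1$, and let
$L = F((\pi))$.

Pick a point $\eta_0 \in Y(\kappa)$. Setting $x = 0$ and $w = 0$, the points
$\eta$ and $\eta_0$ define two $F[[\pi]]$-points $p$ and $p_0$ of $P$ over
$\theta = \pi^m$. The corresponding $L$-points lie in $W$. Resolve the
singularities of the closure of $W_\Omega$ in $P_\Omega$ by a morphism that is
an isomorphism over $W_\Omega$. By Proposition~\ref{p:Rtrivial}, the two
$L$-points are $R$-equivalent on the resolution, and hence on $P_L$. By
Proposition~\ref{p:specialize}, the specializations of $p$ and $p_0$ are
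$R$-equivalent in $P_0(F)$. The first one is in $\Sigma$. The second one is not,
since $\eta_0 \ne \eta$. This contradicts the claim.
\end{proof}

When $g$ depends on a parameter $t$, no fixed pair $(\sigma,\tau)$ is
independent of every value of $t$. We get around this by using several pairs at
once.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Shrink $T$ and choose $g$ as in Proposition~\ref{p:normal}. Let $d = \dim T$,
and let $k_0 \subset \C$ be a countable algebraically closed field over which
$T$ and $g$ are defined. Choose complex numbers
$\sigma_0,\tau_0,\dots,\sigma_d,\tau_d$ that are algebraically independent over
$k_0$.

For each $i$, the equations \eqref{eq:Z} with $\sigma = \sigma_i$ and
$\theta = \tau_i$ define an affine scheme over $T$. The locus where the relative
Jacobian matrix has rank $r+1$ is smooth over $T$, and a point of $Y$ gives it a
section. The connected components of the fibers that meet this section form an
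open set $\cW_i$ \cite[15.6.5]{EGA}. Hence
\[
\cW := \cW_0 \times_T \dots \times_T \cW_d \longrightarrow T
\]
is smooth and quasi-projective, with irreducible fibers
$\cW_t = \prod_{i=0}^d W(g^t,\sigma_i,\tau_i)$. By resolution of singularities,
$\cW$ is a dense open subset of a smooth variety that is projective over $T$.
Restricting this variety over a suitable dense open set $T^\circ \subset T$, we
obtain a smooth projective morphism $f \colon X \to T^\circ$ such that $\cW_t$
is dense in $X_t$ for every $t \in T^\circ$.

If $t \in S$, then $g^t$ is isotropic over $K$. Every factor of $\cW_t$ is then
rational by Proposition~\ref{p:rational}, and so is $X_t$. For arbitrary $t$,
the same proposition and Proposition~\ref{p:normal}(b) show that $X_t$ has
unirational parametrizations of degrees dividing $2^{d+1}$ and $3^{d+1}$. This
proves (c).

Suppose that $t \notin S$. Let $k \subset \C$ be the algebraic closure of the
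field generated over $k_0$ by the coordinates of $t$. It has transcendence
degree at most $d$ over $k_0$. If each pair $(\sigma_i,\tau_i)$ were
algebraically dependent over $k$, then the field generated over $k$ by all the
pairs would have transcendence degree at most $d + (d+1) < 2d+2$ over $k_0$,
against our choice. So some pair $(\sigma_i,\tau_i)$ is algebraically
independent over $k$. The system $g^t$ is anisotropic over $K$, and hence over
$k(b_1,\dots,b_n)$. By Proposition~\ref{p:irrational}, the factor
$W(g^t,\sigma_i,\tau_i)$ is not retract rational. Therefore $X_t$ is not retract
rational. This proves (a) and (b).
\end{proof}

\begin{rmk}
The restriction of a section locus to a subvariety is a section locus. By
Noetherian induction, $T$ has a finite stratification such that the conclusion
of Theorem~\ref{t:main} holds over the whole of each stratum.
\end{rmk}

\begin{rmk}
The transcendence of the $\sigma_i$ and $\tau_i$ is essential to the argument.
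Even if $V \to B \to T$ is defined over $\Q$, we do not claim that $f$ can be
defined over a number field.
\end{rmk}

\section{Hecke orbits}

To prove Corollary~\ref{c:hecke} we must express an arbitrary Diophantine
condition on isogenies by the existence of a point on a projective scheme. In
particular we cannot use inequations. The following lemma is the only tool
needed.

Let $\mathcal C \subset \P^1 \times \P^1 \times \P^2$ be the closure of the conic
bundle $aX_0^2 + a'X_1^2 = X_2^2$, where $a,a'$ are affine coordinates on the
first two factors. Every fiber of $\mathcal C \to \P^1 \times \P^1$ is the zero
locus of a ternary quadratic form. For an elliptic curve $C$ with equation
$y^2 = F(x)$, we regard $y$ as a morphism $C \to \P^1$.

\begin{lem}
\label{l:dependent}
Let $M$ be a complex abelian variety with function field $L$, let $C$ and $C'$
be complex elliptic curves, and let $R \in C(L)$ and $R' \in C'(L)$. The fiber
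of $\mathcal C$ over $(y(R),y(R'))$ has an $L$-point if and only if the morphism
$(R,R') \colon M \to C \times C'$ is not surjective.
\end{lem}

\begin{proof}
If the morphism is not surjective, then the fiber is defined over a subfield of
$L$ of transcendence degree at most one over $\C$, and it has a point by Tsen's
theorem. If the morphism is surjective, then it is smooth, being a translate of
a homomorphism. The function $y$ has simple zeros. So $a = y(R)$ and
$a' = y(R')$ are part of a regular system of parameters at some point of $M$,
and $L$ embeds in $L_0((a))((a'))$ for some field $L_0$. Over this field the
form $aX_0^2 + a'X_1^2 - X_2^2$ is anisotropic, because its three terms have
distinct valuations modulo $2\Z^2$.
\end{proof}

We say that the pair $(R,R')$ is \emph{dependent} if it satisfies the equivalent
conditions of the lemma.

\begin{prop}
\label{p:hecke}
Let $A$ be a recursively enumerable set of positive integers that contains all
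positive divisors of its elements, and let $T = \A^1 \smallsetminus \{0,1728\}$.
Then $S_A \cap T$ is a section locus.
\end{prop}

\begin{proof}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}, $A$ is
the set of values taken by one unknown $a_0$ on the integer solutions of a
polynomial equation with integer coefficients. After adding unknowns, we may
replace this equation by a finite system $\mathcal E$ of equations of the forms
$a = 1$, $a + b = c$ and $ab = c$.

Write $E$ as $y^2 = F(x)$ and $E_j$ as $y^2 = F_j(x)$, where the coefficients of
$F_j$ are regular functions of $j \in T$. Let $B \subset T \times \A^3$ be the
open set where $F(x_1)F(x_2)F_j(x_3) \ne 0$. Let $\wt B \to B$ be the \'etale
cover obtained by taking square roots of these three functions. Then $\wt B_j$
is an open subset of $M = E \times E \times E_j$. For given $j$, put
$K = \C(B_j)$ and $L = \C(M)$, and regard the projections $z_1,z_2,z_3$ of $M$
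as $L$-points of its factors.

For $C = E$ or $C = E_j$, let $C^{(i)}$ be the quadratic twist of $C$ by the
$i$-th square root. This is an elliptic scheme over $B$ that is identified with
$C$ over $\wt B$. Its $K$-points are the morphisms $M \to C$ that are odd in
$z_i$ and even in the other two variables. These are the points
$\phi(z_i) + \varepsilon$, where $\phi$ is a homomorphism and $\varepsilon$ is a
$2$-torsion point. We call $\phi$ the \emph{slope} of the point. Recall that
$\End(E) = \Z$.

Let $V_0 \to B$ be the fiber product of twists whose $K$-points consist of the
following data:
\begin{itemize}
\item for each unknown $a$ of $\mathcal E$, points $P_a \in E^{(1)}(K)$ and
$P'_a \in E^{(2)}(K)$;
\item points $Q \in E_j^{(1)}(K)$ and $Q' \in E^{(3)}(K)$.
\end{itemize}
Denote the slopes of $P_a$ and $P'_a$ by $a$ and $a'$, and those of $Q$ and $Q'$
by $\phi \in \Hom(E,E_j)$ and $\psi \in \Hom(E_j,E)$. Whether a pair of
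$L$-points is dependent is not affected by translations. A computation with
$2 \times 2$ matrices gives the following table.
\[
\begin{array}{ll}
\text{the pair} & \text{is dependent if and only if} \\ \hline
(z_1 + z_2,\; P_a + P'_a) & a = a' \\
(z_1 + z_2,\; P_a + z_2) & a = 1 \\
(z_1 + z_2,\; P_a + P_b + P'_c) \qquad & a + b = c' \\
(P_a + z_2,\; P_c + P'_b) & ab' = c \\
(Q + z_3,\; P_{a_0} + Q') & \psi \circ \phi = a_0
\end{array}
\]
We use the pair in the first row for each unknown, the appropriate pair from the
next three rows for each equation of $\mathcal E$, and the pair in the last row.

The $y$-coordinates of each of these pairs define a morphism
$V_0 \times_B \wt B \to \P^1 \times \P^1$. Pull back $\mathcal C$ along this
morphism, and take the Weil restriction along the finite \'etale map
$V_0 \times_B \wt B \to V_0$. Let $V$ be the fiber product over $V_0$ of the
resulting schemes. It is projective over $B$. By Lemma~\ref{l:dependent}, a
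$K$-point of $V_0$ lifts to $V$ if and only if all the chosen pairs are
dependent. Hence $j \in \Sec(V/B)$ if and only if there are homomorphisms
$\phi \colon E \to E_j$ and $\psi \colon E_j \to E$ such that $\psi \circ \phi$
is multiplication by an element of $A$.

This condition forces $E_j$ to be isogenous to $E$. In that case $\Hom(E,E_j)$
is generated by an isogeny of degree $\delta(j)$, and $\Hom(E_j,E)$ is generated
by its dual. The compositions $\psi \circ \phi$ are then exactly the multiples
of $\delta(j)$. So the condition says that $\delta(j)$ divides an element of
$A$, that is, $\delta(j) \in A$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:hecke}]
That (ii) implies (i) follows from Proposition~\ref{p:hecke} and
Theorem~\ref{t:main}.

Assume (i). The family $f$ and the curve $E$ are defined over the algebraic
closure $k \subset \C$ of a finitely generated field, and $k$ is a computable
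field. For $m \ge 1$, the set $H_m$ of those $j$ with $\delta(j) = m$ consists
of the roots of $\Phi_m(j(E),j)$, where $\Phi_m$ is the $m$-th modular
polynomial. The sets $H_m \subset k$ are nonempty and disjoint, so all but
finitely many of them lie in $T^\circ$. For such $m$, we have $m \in A$ if and
only if $X_j$ is rational for some $j \in H_m$. A variety over $k$ is rational
over $\C$ if and only if it is rational over $k$. When this is so, it can be
confirmed by searching through all pairs of rational maps over $k$, to and from
projective space, for a mutually inverse pair. Thus $A$ differs by a finite set
from a recursively enumerable set, and so it is recursively enumerable.
\end{proof}

\begin{eg}
Let $A$ consist of $1$ and the primes $p$ such that $p+2$ is also prime.
Corollary~\ref{c:hecke} gives a smooth one-parameter family of projective
varieties whose rational locus is Zariski dense if and only if there are
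infinitely many twin primes. If we take instead a recursively enumerable set of
primes that is not recursive, we get a one-parameter family whose rational
fibers lie in the explicit finite sets $H_p$ and $H_1$, but for which no
algorithm decides which $H_p$ occur. On the other hand, we do not know whether
sets as simple as $\Z$ or $\ov\Q$ can be, up to finitely many points, rational
loci in the affine line.
\end{eg}

\end{document}
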